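\documentclass[11pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\set}{\mathcal}
\newcommand{\RS}{\mathrm{RS}}

\begin{document}
\title{Exact Maximum-Likelihood Decoding in Subexponential Time, and Coding Theorems via the R\'enyi Divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that codes which perform like random codes can be decoded by the maximum-likelihood (ML) rule, exactly and for every received word, in subexponential time. A Reed--Solomon code over a prime field is concatenated with arbitrary inner codes of logarithmic length, whose words are labeled at random. Except with superexponentially small probability, the resulting code of length $n$ has a deterministic decoder which finds a most likely codeword in $\exp(O(n\log\log n/\log n))$ steps, simultaneously for all memoryless channels with the given finite input alphabet. The proof combines interpolation with hidden derivatives and a covering theorem, which forces a most likely codeword into the range of the interpolation.

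Three coding theorems follow, each with an exact ML decoder of this complexity. The first attains the capacity and dispersion of a discrete memoryless channel. The second gives binary codes on the Gilbert--Varshamov bound, whose distance spectrum has R\'enyi divergence $o(n)$ of every order from the binomial distribution. The third attains the random coding exponent at every rate below capacity, with $O(n^2)$ decoding operations on average.
\end{abstract}

\section{Introduction}

The distance spectrum is the main tool for bounding the error probability of a block code under ML decoding. Shulman and Feder \cite{SF} proved that a binary linear code with a nearly binomial spectrum attains the random coding exponent on symmetric channels. Sason \cite{Sason} measured the deviation from the binomial spectrum by R\'enyi divergences, with the Shulman--Feder bound corresponding to the order infinity. Such bounds are ordinarily read as benchmarks, since the decoder they describe is regarded as out of reach.

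There are good reasons for this view. ML decoding is NP-hard for general linear codes \cite{BMvT}, and for Reed--Solomon codes over large fields \cite{GV}. The trellis of an asymptotically good code has exponentially many states \cite{LV}, and the faster general methods of minimum-distance decoding still take exponential time \cite{BKvT}. To our knowledge, no asymptotically good family of codes over a fixed alphabet was known to admit exact ML decoding in time $e^{o(n)}$. For the average running time, Xu and Hassibi \cite{XH} obtained a polynomial bound for certain expander codes on the binary symmetric channel, in a restricted range of rates and crossover probabilities.

Concatenated codes illustrate the gap. Thommesen showed that Reed--Solomon codes with random inner codes meet the Gilbert--Varshamov bound \cite{Th83}, and that they attain the random coding exponent under ML decoding \cite{Th87}. The classical algebraic decoders attain only the smaller exponents of Forney \cite{Forney} and of Blokh and Zyablov \cite{BZ}.

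The main result of this paper, Theorem~\ref{thm:ML}, is that such concatenated codes have an \emph{exact} ML decoder whose \emph{worst-case} running time is $\exp(O(n\log\log n/\log n))$. The outer field must be prime and the inner words must be labeled at random. Apart from their logarithmic length, the inner codes are arbitrary. Nothing is assumed about the channel or the received word. In particular, the rate may exceed the capacity.

The algebraic tool is the hidden-derivative interpolation of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}, which list decodes Reed--Solomon codes over prime fields up to capacity. Jeronimo \cite{Jer} analyzed it with a free order of derivatives and with lists of input symbols; see also \cite{HKS}. We use a soft-input form of their argument, with variable multiplicities as in Koetter and Vardy \cite{KV}, followed by Kopparty's root finding \cite{Kop}. No novelty is claimed for this mechanism.

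A list decoder is not yet an ML decoder, since the most likely codeword may lie outside its range. The new step rules this out. We prove that, after a random labeling, every product of likelihood level sets whose size slightly exceeds the number of syndromes contains a codeword. This holds for all channels and received words at once. A codeword outside the range of the list decoder is then dominated, in every inner block, by a codeword inside it.

The results are asymptotic. The codes are nonlinear over the channel alphabet and are obtained by random selection. We do not obtain polynomial worst-case time for asymptotically good codes.

Section~\ref{sec:list} gives the list decoder. Section~\ref{sec:ML} proves the covering theorem and the main result. Section~\ref{sec:coding} derives the three coding theorems. The technical lemmas are proved in the appendices. Logarithms are natural unless a base is indicated.

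\subsection*{Definitions and Notation}

The input alphabet $\set X$ is finite, with $|\set X|\ge2$. A memoryless channel is given by densities $W(y|x)$ on an arbitrary output space. We write $\epsilon_n=\log\log n/\log n$, and $h$ denotes the binary entropy function. In bounds on the error probability, ties count as errors.

\begin{definition}[Exact ML decoder]
An exact ML decoder for a code $x(1),\dots,x(M)\in\set X^n$ is a deterministic algorithm which, given arbitrary weights $w_t(x)\ge0$ for $1\le t\le n$ and $x\in\set X$, returns an index $i$ that maximizes $\prod_t w_t(x_t(i))$.
\end{definition}

For a received word $y$, one takes $w_t(x)=W(y_t|x)$. An arithmetic operation or comparison on weights counts as one step, as does an operation in the prime field below. For rational weights, the bit complexity of our decoders is larger by a factor which is polynomial in the input length.

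\begin{definition}[R\'enyi divergence]
For densities $P,Q$ and $\alpha\in(0,1)\cup(1,\infty)$,
$D_\alpha(P\|Q)=\frac1{\alpha-1}\log\int P^\alpha Q^{1-\alpha}$.
The orders $1$ and $\infty$ are defined by continuity. In particular, $D_\infty(P\|Q)=\log\max (P/Q)$ on a finite set.
\end{definition}

This divergence is nondecreasing in $\alpha$, and it satisfies the data processing inequality \cite{EH}.

\begin{definition}[Random coding exponent]
For an input distribution $P_X$ and $\rho\in[0,1]$,
\begin{align}
E_0(\rho)&=-\log\int\Bigl(\sum_x P_X(x)W(y|x)^{\frac1{1+\rho}}\Bigr)^{1+\rho}\mathrm dy,\\
E_{\rm r}(R)&=\max_{0\le\rho\le1}\{E_0(\rho)-\rho R\}.
\end{align}
\end{definition}

Let $I$ be the mutual information. It is classical that $E_0(\rho)/\rho=\min_{Q_Y}D_{1/(1+\rho)}(P_XW\|P_X\times Q_Y)$, and that this quantity increases to $I$ as $\rho\downarrow0$ \cite{Gal,Verdu}. Hence $E_0(\rho)\le\rho I$, and $E_{\rm r}(R)>0$ exactly when $R<I$.

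\begin{definition}[Concatenated code]\label{def:code}
Let $p$ be a prime, $\F=\F_p$, and $1\le k\le p$. The Reed--Solomon code is
\[
\RS_k=\{(f(a))_{a\in\F}\colon f\in\F[X],\ \deg f<k\}.
\]
For each $a\in\F$, let $\psi_a\colon\{1,\dots,p\}\to\set X^m$ be an \emph{inner code}, not necessarily injective, and let $\sigma_a\colon\F\to\{1,\dots,p\}$ be a bijection, called a \emph{labeling}. Put $\phi_a=\psi_a\circ\sigma_a$. The concatenated code maps $c\in\RS_k$ to $(\phi_a(c_a))_{a\in\F}$. It has length $n=pm$ and $M=p^k$ messages.
\end{definition}

Throughout, $p$ exceeds a sufficiently large absolute constant, and $\lambda=\log p$. If $m=\Theta(\log p)$, then $\lambda^{O(p)}=e^{O(n\epsilon_n)}$.

\section{Listing the Reed--Solomon Codewords with a Constrained Rank Product}\label{sec:list}

A \emph{ranking} is a family of bijections $r_a\colon\F\to\{1,\dots,p\}$, one for each $a\in\F$. The \emph{rank product} of a word $c\in\F^p$ is
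\begin{equation}
\Pi(c)=\prod_{a\in\F}r_a(c_a).
\end{equation}
This section shows that the codewords whose rank product is at most about $p^{p-k}$, the number of syndromes, can be listed in time $\lambda^{O(p)}$.

The Hasse derivatives of $f$ are defined by $f(X+T)=\sum_jf^{[j]}(X)T^j$. Let
\begin{equation}
b=\lfloor p/\lambda^2\rfloor,\qquad d=\lfloor p/\lambda\rfloor .
\end{equation}
For $G\in\F[X,Y_0,\dots,Y_d]$, put $G_f(X)=G(X,f,f^{[1]},\dots,f^{[d]})$. We call $G$ \emph{small} if its degree in $X$ is less than $bp$, and its total degree in $Y_0,\dots,Y_d$ is less than $b(1+\lambda)$. For small $G$ and $\deg f<k$,
\begin{equation}\label{eq:deg}
\deg G_f<b(2p+k\lambda)<p^2 .
\end{equation}

\begin{lemma}\label{lem:interp}
Given a ranking, one can find in time $e^{O(p)}$ a nonzero small polynomial $G$ such that $G_f=0$ for every $f$ of degree less than $k$ whose codeword $c$ satisfies $\Pi(c)\le p^{p-k}\lambda^{-7p}$.
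\end{lemma}
\begin{IEEEproof}See Appendix~\ref{app:list}.\end{IEEEproof}

The next lemma is a case of \cite[Theorem~4.3]{Kop}. Its proof is included for completeness.

\begin{lemma}\label{lem:roots}
Given a nonzero small polynomial $G$, all $f\in\F[X]$ with $\deg f<k$ and $G_f=0$ can be listed in time $e^{O(p)}$.
\end{lemma}
\begin{IEEEproof}See Appendix~\ref{app:list}.\end{IEEEproof}

\begin{proposition}\label{prop:list}
For every ranking and every $K\ge1$, the set
\[
\{c\in\RS_k\colon \Pi(c)\le Kp^{p-k}\}
\]
can be listed deterministically in time $K\lambda^{7p}e^{O(p)}$. The same expression bounds its size.
\end{proposition}
\begin{IEEEproof}
Let $s$ be the least integer with $p^s\ge K\lambda^{7p}$. If $s\ge k$, exhaustive search suffices. Otherwise, write $f=g+f_0$, where $g$ consists of the $s$ highest terms and $\deg f_0<k-s$. For each of the $p^s$ choices of $g$, consider the ranking $u\mapsto r_a(g(a)+u)$. If $f$ belongs to the required set, then the rank product of $f_0$ for this ranking is at most
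\[
Kp^{p-k}\le p^{p-(k-s)}\lambda^{-7p}.
\]
Lemmas~\ref{lem:interp} and~\ref{lem:roots}, applied with dimension $k-s$, produce a list which contains $f_0$. Finally, discard the candidates whose rank product is too large.
\end{IEEEproof}

\section{Exact ML Decoding in Subexponential Time}\label{sec:ML}

Given the weights, the likelihood of an index $i\in\{1,\dots,p\}$ in block $a$ is the product of the $m$ weights of that block along $\psi_a(i)$. Sort the indices by decreasing likelihood, breaking ties by the index. Let $r_a(u)$ be the position of $\sigma_a(u)$ in this ordering. This defines the \emph{likelihood ranking}. In view of Proposition~\ref{prop:list}, ML decoding reduces to the following question.

\begin{question}
How large can the rank product of a most likely codeword be, when the weights are chosen by an adversary who knows the code?
\end{question}

We show that, for almost all labelings, it cannot be much larger than $p^{p-k}$. A \emph{box} is a product of nonempty subsets of $\F$, and its \emph{volume} is its cardinality. We begin with a single random box.

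\begin{lemma}\label{lem:var}
Let $\set C\subseteq\F^N$ be a coset of a linear maximum-distance-separable (MDS) code of dimension $k'\ge1$. Let $A_1,\dots,A_N$ be independent, with $A_i$ uniform among the subsets of $\F$ of a given size $\ell_i\ge1$. Then
\begin{equation}
\Pr\Bigl[\set C\cap\prod_iA_i=\emptyset\Bigr]\le\frac{2^N}{\nu},\qquad \text{where }\ \nu=p^{k'-N}\prod_i\ell_i .
\end{equation}
\end{lemma}
\begin{IEEEproof}See Appendix~\ref{app:cover}.\end{IEEEproof}

This probability is too large for a union bound over received words. It can be reduced by placing many independent boxes inside one box. A factor of order $J$ on each side raises the probability to the power $J$.

\begin{lemma}\label{lem:boost}
Let $J\ge1$ be an integer. Let $A_a$, $a\in\F$, be independent and uniform among the subsets of given sizes $\ell_a\ge1$. If $\prod_a\ell_a\ge(12J)^pp^{p-k}$, then
\begin{equation}
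\Pr\Bigl[\RS_k\cap\prod_aA_a=\emptyset\Bigr]\le e^{-Jp}.
\end{equation}
\end{lemma}
\begin{IEEEproof}See Appendix~\ref{app:cover}.\end{IEEEproof}

Fix the inner codes. A nonempty set $B\subseteq\{1,\dots,p\}$ is \emph{admissible at $a$} if, for some weights, it consists of consecutive indices in the ordering of block $a$. This notion does not depend on the labelings. An \emph{admissible box} is a box $\prod_a\sigma_a^{-1}(B_a)$ where each $B_a$ is admissible at $a$. Put
\begin{equation}
\kappa=m|\set X|,\qquad J=\lceil5\kappa\lambda\rceil,\qquad v_0=(12J)^pp^{p-k}.
\end{equation}

\begin{proposition}\label{prop:cover}
There are at most $p^{4\kappa p}$ admissible boxes. If the labelings are independent and uniform, then, with probability at least $1-p^{-n}$, every admissible box of volume $v\ge v_0$ contains at least $v/(3v_0)$ words of $\RS_k$.
\end{proposition}
\begin{IEEEproof}
The number $F(s,\kappa)$ of sign vectors in $\{-,0,+\}^s$ that $s$ linear forms can take on $\mathbb R^\kappa$ is at most $(2s+1)^\kappa$. Indeed, a new form splits only the faces which are cut by its kernel, so $F(s,\kappa)\le F(s-1,\kappa)+2F(s-1,\kappa-1)$, and induction applies.

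A block has $\kappa$ weights, and there are $2^\kappa$ choices for the set of those which vanish. Given this set, the ordering is determined by the signs of at most $\binom p2$ linear forms in the logarithms of the other weights. A block therefore has at most $(2p^2)^\kappa$ orderings, and at most $p^2(2p^2)^\kappa\le p^{4\kappa}$ admissible sets. This proves the first claim.

For fixed sets $B_a$, the sets $\sigma_a^{-1}(B_a)$ are independent and uniform of the respective sizes. By Lemma~\ref{lem:boost}, the probability that some admissible box of volume at least $v_0$ misses $\RS_k$ is at most
\[
p^{4\kappa p}e^{-Jp}\le p^{-\kappa p}\le p^{-n}.
\]
Suppose that this does not happen. An admissible box of volume at least $3v_0$ can be cut along one side into two admissible boxes, each having at least a third of its volume. Repeating this partitions any admissible box of volume $v\ge v_0$ into admissible boxes with volumes in $[v_0,3v_0)$. There are at least $v/(3v_0)$ of them, and each contains a codeword.
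\end{IEEEproof}

\begin{lemma}\label{lem:pareto}
Let $v\ge1$, and suppose that a nonempty set $\set D\subseteq\RS_k$ meets every admissible box of volume at least $v$. Then, for all weights, some most likely word $c$ of $\set D$ satisfies $\Pi(c)<2v$ for the likelihood ranking.
\end{lemma}
\begin{IEEEproof}
Among the most likely words of $\set D$, choose $c$ with the least rank product, and suppose that $\Pi(c)\ge2v$. Then $r_{a_0}(c_{a_0})\ge2$ for some $a_0$. The set
\[
\{u\in\F^p\colon r_a(u_a)\le r_a(c_a)\ \text{for all }a,\ \ r_{a_0}(u_{a_0})<r_{a_0}(c_{a_0})\}
\]
is an admissible box of volume at least $\Pi(c)/2\ge v$. It contains a word $c'\in\set D$. In every block, $c'$ is at least as likely as $c$, so $c'$ is also a most likely word. But $\Pi(c')<\Pi(c)$, a contradiction.
\end{IEEEproof}

\begin{theorem}\label{thm:ML}
Let $k$, $m$, $\set X$ and the inner codes in Definition~\ref{def:code} be arbitrary, and let the labelings be independent and uniform. With probability at least $1-p^{-n}$, the concatenated code has an exact ML decoder whose running time on every input is at most
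\begin{equation}
\bigl(m|\set X|\log p\bigr)^{O(p)},
\end{equation}
with an absolute implied constant. The decoder is a single algorithm which reads the inner codes and labelings as data. For fixed $\set X$ and $m=\Theta(\log p)$, its running time is $\exp(O(n\log\log n/\log n))$.
\end{theorem}
\begin{IEEEproof}
The decoder computes the likelihood ranking. It then applies Proposition~\ref{prop:list} with $K=2(12J)^p$ to list all codewords with $\Pi(c)\le2v_0$, and returns the most likely word of the list. Since $J=O(\kappa\lambda)$, the running time is as stated. If the conclusion of Proposition~\ref{prop:cover} holds, then Lemma~\ref{lem:pareto} applies with $\set D=\RS_k$ and $v=v_0$. For all weights, the list thus contains a most likely codeword.
\end{IEEEproof}

\begin{remark}
The $L$ most likely codewords can be found in $O(L)$ times the same running time. Order the codewords by likelihood, with ties broken by the rank product. If $\Pi(c)\ge6Lv_0$, the box in the proof of Lemma~\ref{lem:pareto} contains $L$ codewords which precede $c$.
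\end{remark}

\section{Coding Theorems via the R\'enyi Divergence}\label{sec:coding}

Theorem~\ref{thm:ML} leaves the inner codes free. This section makes three choices of them. The block lengths are $n=pm$, where $p$ runs through all sufficiently large primes. Implied constants may depend on the channel, the input distribution and the other fixed parameters.

\subsection{Comparison with the Fully Random Ensemble}

In the \emph{$P_X$-ensemble}, all letters of all inner codes are independent with distribution $P_X$, and the labelings are independent and uniform. The words $\phi_a(u)$ are then independent with distribution $P_X^m$. Let $q$ be the least positive value of $P_X$.

\begin{theorem}\label{thm:ens}
In the $P_X$-ensemble, let $\mathbf X$ be the codeword of a fixed message, and let $\mathbf X'$ be the codeword of a uniformly chosen different message. Then
\begin{equation}\label{eq:Dinf}
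\Delta\triangleq D_\infty\bigl(P_{\mathbf X\mathbf X'}\,\|\,P_X^n\times P_X^n\bigr)\le q^{-m}.
\end{equation}
On every memoryless channel, the ensemble average of the ML error probability satisfies
\begin{align}
\overline P_{\rm e}&\le\E\Bigl[\min\bigl\{1,\,(M-1)e^{\Delta}\Pr[W^n(\mathbf Y|\bar{\mathbf X})\ge W^n(\mathbf Y|\mathbf X)\mid\mathbf X,\mathbf Y]\bigr\}\Bigr]\label{eq:RCU}\\
&\le\exp\Bigl(-nE_{\rm r}\Bigl(\frac{\log M+\Delta}{n}\Bigr)\Bigr),\label{eq:SF}
\end{align}
where $\mathbf Y$ is the output for the input $\mathbf X$, and $\bar{\mathbf X}\sim P_X^n$ is independent of both.
\end{theorem}

\begin{remark}
For $\Delta=0$, \eqref{eq:RCU} is the random-coding union bound of \cite{PPV}. The form of \eqref{eq:SF} is that of the Shulman--Feder bound, as written in \cite{Sason}.
\end{remark}

\begin{IEEEproof}
Suppose that the two outer codewords agree in $z$ positions. Their inner words are equal in those blocks and independent in the others, so their joint probability mass function is at most $q^{-mz}$ times $P_X^n\times P_X^n$. The difference of the two message polynomials is uniform among the nonzero polynomials of degree less than $k$. It vanishes on a given set $S$ with probability at most $p^{-|S|}$. With $t=q^{-m}$, it follows that
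\[
e^\Delta\le\E[t^z]\le\sum_{S\subseteq\F}(t-1)^{|S|}p^{-|S|}=\Bigl(1+\frac{t-1}p\Bigr)^p\le e^t .
\]
Since $\mathbf X\sim P_X^n$, the conditional distribution of $\mathbf X'$ given $(\mathbf X,\mathbf Y)$ is at most $e^\Delta P_X^n$. The conditional union bound gives \eqref{eq:RCU}. Markov's inequality with exponent $\frac1{1+\rho}$, and the bound $\min\{1,x\}\le x^\rho$, give \eqref{eq:SF}.
\end{IEEEproof}

\begin{corollary}\label{cor:disp}
Consider a discrete memoryless channel with capacity $C$ and dispersion $V>0$. Let $\varepsilon,\eta\in(0,\frac12)$, and let $\Phi$ be the standard normal distribution function. There are codes with average error probability at most $\varepsilon$ and
\begin{equation}\label{eq:disp}
\log M\ge nC-\sqrt{nV}\,\Phi^{-1}(1-\varepsilon)-O(n^\eta),
\end{equation}
which have $O(n^2)$ encoding time and an exact ML decoder with running time $e^{O(n\epsilon_n)}$.
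\end{corollary}
\begin{IEEEproof}
Let $P_X$ attain $C$ and $V$, and take $m=\lfloor\eta\lambda/\log(1/q)\rfloor$. Then $\Delta\le n^\eta$. Let $\imath$ be the information density of $(\mathbf X,\mathbf Y)$. The conditional probability in \eqref{eq:RCU} is at most $e^{-\imath}$, so
\[
\overline P_{\rm e}\le\Pr[\imath\le\log M+\Delta+\log n]+\tfrac1n .
\]
By the Berry--Esseen theorem, this is at most $\varepsilon-\frac1n$ for some $M=p^k\le e^{nC}$ which satisfies \eqref{eq:disp}. Here $k\le p$, because $C\le\log(1/q)$. Conditioning on the event of Theorem~\ref{thm:ML} increases the average by a factor of at most $(1-p^{-n})^{-1}$. Some code in that event therefore has error probability at most $\varepsilon$. Encoding consists of polynomial evaluation and table lookup.
\end{IEEEproof}

The first two terms of \eqref{eq:disp} are optimal over all codes and decoders \cite{PPV}.

\subsection{Binary Codes with a Binomial Distance Spectrum}

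For a codeword $x$ of a binary code, let $S_l(x)$ be the number of other codewords at Hamming distance $l$ from $x$. As in \cite{Sason}, we compare
\[
P_{n,x}(l)=\frac{S_l(x)}{M-1}\qquad\text{with}\qquad Q_n(l)=2^{-n}\binom nl .
\]
The next theorem removes all close pairs from a concatenated code, while preserving the covering property on which exact decoding depends.

\begin{theorem}\label{thm:GV}
Let $\delta\in(0,\frac12)$ and $R=\log2-h(\delta)$. There are binary codes of rate $R-O(\epsilon_n)$ with the following properties.
\begin{enumerate}[a)]
\item The description length, the encoding time and the running time of an exact ML decoder are all $e^{O(n\epsilon_n)}$.
\item The minimum distance exceeds $\delta n$.
\item For every codeword $x$ and every $\alpha\in(0,\infty]$, we have $D_\alpha(P_{n,x}\|Q_n)=O(n\epsilon_n)$.
\item On every memoryless binary-input output-symmetric channel, the maximal ML error probability is at most
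\[
\exp\bigl(-n\max\{E_{\rm r}(R),E_{\rm ex}(R)\}+O(n\epsilon_n)\bigr).
\]
Here $P_X$ is uniform, $Z$ is the Bhattacharyya parameter of the channel, and
\[
E_{\rm ex}(R)=\min_{\delta\le\omega\le1-\delta}\bigl\{\omega\log\tfrac1Z+h(\delta)-h(\omega)\bigr\}
\]
is the expurgated exponent.
\end{enumerate}
\end{theorem}

The proof selects local minima of random priorities, as in Luby's algorithm \cite{Luby}. For a reflexive and symmetric relation $\Gamma$, let $\Gamma(c)$ be the set of elements related to $c$. Call $c$ a \emph{$\Gamma$-minimum} if its priority is strictly smaller than that of every other element of $\Gamma(c)$.

\begin{lemma}\label{lem:minima}
Let $g$ be an integer with $|\Gamma(c)|\le g$ for all $c$. Let the priorities be $g^3$-wise independent and uniform on an ordered set of size at least $g^2$. Then any given set of at least $g^4$ elements contains a $\Gamma$-minimum, except with probability at most $e^{-g/2}$.
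\end{lemma}
\begin{IEEEproof}See Appendix~\ref{app:minima}.\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:GV}]
Let $m=\lceil\log_2p\rceil$ and $k=\lceil nR/\lambda\rceil$, so that $k/p\to R/\log2\in(0,1)$. Take injective inner codes, and fix labelings which satisfy Proposition~\ref{prop:cover}. We identify the words of $\RS_k$ with their binary images.

\emph{Counting nearby words.} Fix $x\in\{0,1\}^n$, and rank the symbols of each block by the distance of their inner words from that block of $x$. A symbol at distance $l$ has rank at most $\exp(mh(\min\{l/m,\frac12\}))$. The exponent is concave and nondecreasing in $l$. Hence, for $\omega\in[\delta,\frac12]$, a codeword $c$ within distance $\omega n$ of $x$ satisfies
\[
\Pi(c)\le e^{nh(\omega)}\le p\,2^p\,e^{n(h(\omega)-h(\delta))}\,p^{p-k},
\]
where we used $2^n\le(2p)^p$ and $e^{nR}\ge p^{k-1}$. By Proposition~\ref{prop:list}, the number of these codewords, and the time needed to list them, are at most
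\begin{equation}\label{eq:ball}
\Lambda\, e^{n(h(\omega)-h(\delta))},\qquad\text{where }\ \Lambda=\lambda^{O(p)}.
\end{equation}

\emph{Selecting a subcode.} Let $\Gamma$ relate two codewords if their distance is at most $\delta n$ or at least $(1-\delta)n$. Applying \eqref{eq:ball} to $c$ and to its complement gives $|\Gamma(c)|\le2\Lambda$. Let $L=p^j$ be the least power of $p$ with $L\ge\max\{2\Lambda,e^p\}$. Then $L=\lambda^{O(p)}$ and $j=o(k)$.

Partition $\RS_k$ into classes of size $L^4$, according to the $k-4j$ highest coefficients of the message polynomial. Let $\Gamma^+$ relate two words if they are related by $\Gamma$ or belong to the same class. Thus $|\Gamma^+(c)|\le L^5$.

Identify $\RS_k$ with $\F_{p^k}$, ordered lexicographically. Let the priorities be the values of a uniformly random polynomial over this field of degree less than $L^{15}$. They are $L^{15}$-wise independent. We apply Lemma~\ref{lem:minima} twice:
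\begin{itemize}
\item to $\Gamma$ and each class, with $g=L$;
\item to $\Gamma^+$ and the codewords in each admissible box of volume at least $3L^{20}v_0$, with $g=L^5$. Such a box contains at least $L^{20}$ codewords by Proposition~\ref{prop:cover}.
\end{itemize}
The total failure probability is at most $(2^n+p^{8n})e^{-L/2}<1$. Fix priorities for which every class contains a $\Gamma$-minimum and every such box contains a $\Gamma^+$-minimum.

The messages are the classes. A class is encoded by its $\Gamma$-minimum of least priority, with ties broken lexicographically. Let $\set D$ be the resulting code. It has $M=p^k/L^4$ words, which gives the stated rate. The encoder lists $\Gamma(c)$ for each word $c$ of the class, so its running time and description length are $\lambda^{O(p)}$.

\emph{Decoding.} Every $\Gamma^+$-minimum belongs to $\set D$. Hence Lemma~\ref{lem:pareto} applies with $v=3L^{20}v_0$. The decoder lists the words of $\RS_k$ with $\Pi(c)\le2v$, keeps those in $\set D$ by re-encoding their classes, and returns the most likely one. This takes time $\lambda^{O(p)}$ and proves a).

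\emph{Distance spectrum.} Two distinct $\Gamma$-minima are not related by $\Gamma$. This proves b), and shows that $S_l(x)=0$ unless $\delta n<l<(1-\delta)n$. In this range, \eqref{eq:ball} applied to $x$ or to its complement gives
\begin{equation}\label{eq:spec}
S_l(x)\le\Lambda e^{n(h(l/n)-h(\delta))}\le(n+1)\Lambda e^{nR}Q_n(l).
\end{equation}
Dividing by $M-1$ proves c) for $\alpha=\infty$, and hence for all $\alpha$.

\emph{Error probability.} The union bound $\sum_lS_l(x)Z^l$ and \eqref{eq:spec} give the exponent $E_{\rm ex}$. For $E_{\rm r}$, we follow \cite{SF} and apply a uniformly random coordinate permutation and translation to the code. On a symmetric channel, this does not change the error probability of any message. The transmitted word becomes uniform. Given it, a uniformly chosen other codeword takes each value with probability at most $2^{-n}\exp(D_\infty(P_{n,x}\|Q_n))$. Thus \eqref{eq:SF} holds with $\Delta=O(n\epsilon_n)$. Since $E_{\rm r}$ is $1$-Lipschitz, d) follows.
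\end{IEEEproof}

\subsection{Exact ML Decoding in Quadratic Average Time}

If the inner rate is slightly below the mutual information, a conventional decoder usually finds the most likely codeword and certifies it. The decoder of Theorem~\ref{thm:ML} is needed only in the remaining cases. This two-stage principle appears in \cite{XH} with an exponential-time second stage. A subexponential second stage makes it effective at all rates below capacity.

\begin{theorem}\label{thm:avg}
Consider a memoryless channel, an input distribution $P_X$, and $0<R<I$. There are codes of rate at least $R$, with $O(n^2)$ encoding time, whose average error probability under ML decoding is at most $\exp(-nE_{\rm r}(R)+o(n))$. They have an exact ML decoder whose running time is $e^{O(n\epsilon_n)}$ on every input, and $O(n^2)$ on average over a uniform message and the channel output.
\end{theorem}

\begin{remark}
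The exponent of such ensembles under ML decoding goes back to \cite{Th87}, and the optimality test below is of the kind used in generalized minimum-distance decoding \cite{Forney}. The new assertion is the running time of exact decoding.
\end{remark}

\begin{IEEEproof}
Let $R_p$ be the largest number with $E_{\rm r}(R_p)\ge\lambda^{-1/2}$, so that $R_p\to I$. Use the $P_X$-ensemble with $m=\lceil\lambda/R_p\rceil$ and $k=\lceil nR/\lambda\rceil$. Then $k/p\to R/I<1$, and the outer minimum distance $d_0=p-k+1$ is $\Theta(p)$.

Fix the transmitted outer codeword $c$, and let $\mathbf Y_a$ be the output in block $a$. Put $V_a(u)=W^m(\mathbf Y_a|\phi_a(u))$, and note that $V_a(c_a)>0$ almost surely. For $\rho\in(0,1]$, let $s=\frac1{1+\rho}$ and
\[
U_a=\sum_{x\in\set X^m}P_X^m(x)\Bigl(\frac{W^m(\mathbf Y_a|x)}{V_a(c_a)}\Bigr)^s,\qquad\beta(\rho)=p^\rho e^{-mE_0(\rho)}.
\]
Given the transmitted inner words and the outputs, $U_a$ is the conditional mean of $(V_a(u)/V_a(c_a))^s$ for each $u\ne c_a$. Different blocks are independent, and $\E[U_a^\rho]=e^{-mE_0(\rho)}$.

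\emph{Error probability.} At most $p^{|S|-(p-k)}$ codewords differ from $c$ exactly on a set $S$ with $|S|\ge d_0$. Each is at least as likely as $c$ with conditional probability at most $\prod_{a\in S}U_a$. Therefore
\begin{align*}
\overline P_{\rm e}&\le\sum_{|S|\ge d_0}\E\Bigl[\Bigl(p^{|S|-(p-k)}\prod_{a\in S}U_a\Bigr)^\rho\Bigr]
\le p^{-\rho(p-k)}\bigl(1+\beta(\rho)\bigr)^p\\
&\le\exp\bigl(-n\,[\min\{\rho I,E_0(\rho)\}-\rho R]+o(n)\bigr).
\end{align*}
Since $E_0(\rho)\le\rho I$, optimizing over $\rho$ gives the exponent $E_{\rm r}(R)$.

\emph{The decoder.} For a word $u$ whose likelihoods $V_a(u_a)$ are all positive, let
\[
\gamma_a(u)=\max_{u'\ne u_a}V_a(u')/V_a(u_a).
\]
The first stage chooses a most likely symbol in each block, and runs a Reed--Solomon decoder which corrects fewer than $d_0/2$ errors. It accepts the resulting codeword $\hat c$ if its likelihood is positive and $\prod_{a\in S}\gamma_a(\hat c)<1$ for all $S$ with $|S|\ge d_0$. This is checked by sorting the numbers $\gamma_a(\hat c)$. The stage takes $O(n^2)$ steps. An accepted word is the unique most likely codeword, since every other codeword differs from it in at least $d_0$ blocks. If no word is accepted, the decoder of Theorem~\ref{thm:ML} is run.

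\emph{Average time.} Suppose that $\prod_{a\in S}\gamma_a(c)<1$ for every $S$ with $|S|\ge d_0/2$. Then fewer than $d_0/2$ blocks have $\gamma_a(c)\ge1$, and all symbol errors occur in these blocks. The first stage thus finds and accepts $c$. By the conditional Jensen inequality,
\[
\E[\gamma_a(c)^{s\rho}]\le\E[(pU_a)^\rho]=\beta(\rho).
\]
Choose $\rho$ which attains $E_{\rm r}(R_p)$. Since $p\le e^{mR_p}$, we have $\beta(\rho)\le e^{-m/\sqrt\lambda}$. By Markov's inequality and a union bound over $S$, the probability that the second stage is run is at most
\begin{equation}\label{eq:slow}
2^p\beta(\rho)^{d_0/2}\le\exp\bigl(-\Omega(n/\sqrt{\log n})\bigr).
\end{equation}

By Markov's inequality again, some code satisfies the conclusion of Theorem~\ref{thm:ML} while exceeding neither the ensemble error bound nor \eqref{eq:slow} by more than a factor of $3$. Since $\epsilon_n=o(1/\sqrt{\log n})$, the second stage contributes $o(1)$ to its average running time.
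\end{IEEEproof}

Shorter blocks give a statement in polynomial worst-case time. For comparison, the Viterbi algorithm on a convolutional code with polynomially many states gives only a polynomially small error probability on the binary symmetric channel.

\begin{corollary}
At every rate below the capacity of a memoryless channel with finite input alphabet, there is a sequence of codes with error probability $n^{-\omega(1)}$ and an exact ML decoder with polynomial worst-case running time.
\end{corollary}
\begin{IEEEproof}
Take a code of length $\ell$ from Theorem~\ref{thm:avg}, and use it independently $\lceil e^{\ell\epsilon_\ell}\rceil$ times, for a total length $n$. ML decoding acts separately on the copies, in total time $e^{O(\ell\epsilon_\ell)}=n^{O(1)}$. The error probability is at most $ne^{-\Omega(\ell)}$, and $\ell/\log n\to\infty$.
\end{IEEEproof}

\appendices

\section{Proofs of Lemmas~\ref{lem:interp} and~\ref{lem:roots}}\label{app:list}

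\subsection{Proof of Lemma~\ref{lem:interp}}

The backward Taylor substitution and the use of two degree restrictions are taken from \cite{BCPZZ}. We assume that $\log\lambda\ge3$.

\emph{The monomials.} For a vector $\mathbf e=(e_1,\dots,e_d)$ of nonnegative integers, let $\mathrm{wt}(\mathbf e)=\sum_jje_j$ and $|\mathbf e|=\sum_je_j$. Let $\mathsf N(t)$ be the number of such vectors with $\mathrm{wt}(\mathbf e)\le t$. Since $\mathsf N(t)\le(t+1)^d$ for $t\ge0$, some integer $t^\star\ge0$ maximizes $\mathsf N(t)e^{-t/b}$. Writing $\mathsf N^\star=\mathsf N(t^\star)$, we have
\begin{equation}\label{eq:max}
\mathsf N(t^\star+t)\le e^{t/b}\,\mathsf N^\star\qquad\text{for every integer }t.
\end{equation}
Comparison with $\mathsf N(0)=1$ gives $t^\star\le bd\log(t^\star+1)$. Hence $t^\star\le p^2$, and $t^\star$ can be found by enumeration in time $p^{O(d)}=e^{O(p)}$.

Let $\mathbf e$ be uniform among the $\mathsf N^\star$ vectors of weight at most $t^\star$. By \eqref{eq:max},
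\[
\E[e_j]=\sum_{i\ge1}\frac{\mathsf N(t^\star-ij)}{\mathsf N^\star}\le\sum_{i\ge1}e^{-ij/b}\le\frac bj .
\]
Thus $\E|\mathbf e|\le b(1+\log d)\le b(\lambda-1)$. By Markov's inequality, the set
\[
\set E=\{\mathbf e\colon\mathrm{wt}(\mathbf e)\le t^\star,\ |\mathbf e|\le b\lambda\}
\]
has at least $\mathsf N^\star/\lambda$ elements. We seek $G$ in the span of the monomials
\[
X^iY_0^{e_0}Y_1^{e_1}\cdots Y_d^{e_d},\qquad 0\le i<bp,\quad0\le e_0<b,\quad\mathbf e\in\set E .
\]
Every such $G$ is small, and the number of unknown coefficients is at least
\begin{equation}\label{eq:unk}
\frac{b^2p\,\mathsf N^\star}{\lambda}\ge\frac{p^3\,\mathsf N^\star}{2\lambda^5}.
\end{equation}

\emph{The constraints.} Let $\theta=p/\lambda^6$, and define the multiplicities
\[
\mu(a,u)=\max\Bigl\{0,\Bigl\lfloor b\log\frac{\theta}{r_a(u)}\Bigr\rfloor\Bigr\}\le d .
\]
For each pair $(a,u)$ with $\mu=\mu(a,u)\ge1$, we require that
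\begin{equation}\label{eq:constr}
G\Bigl(a+T,\ u-\sum_{j=1}^d(-T)^jY_j,\ Y_1,\dots,Y_d\Bigr)\equiv0\pmod{T^\mu}
\end{equation}
in $\F[T,Y_1,\dots,Y_d]$. Each factor $Y_j$ introduced by the substitution comes with a factor $T^j$. A monomial $T^t\,Y^{\mathbf e'}$ on the left side therefore has $\mathrm{wt}(\mathbf e')\le t^\star+t$. By \eqref{eq:max}, the number of homogeneous linear equations in \eqref{eq:constr} is at most
\[
\mu\,\mathsf N(t^\star+\mu)\le d\,e^{\mu/b}\,\mathsf N^\star\le\frac{d\,\theta\,\mathsf N^\star}{r_a(u)} .
\]
Summing over $(a,u)$ gives at most $pd\theta(1+\lambda)\mathsf N^\star\le2p^3\mathsf N^\star/\lambda^6$ equations, which is less than \eqref{eq:unk}. A nonzero solution exists. The system has size $p^{O(d)}$, so it can be formed and solved in time $e^{O(p)}$.

\emph{The zeros.} Expanding $f(a)=f((a+T)-T)$ gives
\[
f(a+T)\equiv f(a)-\sum_{j=1}^d(-T)^jf^{[j]}(a+T)\pmod{T^{d+1}}.
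\]
Substitute $Y_j=f^{[j]}(a+T)$ in \eqref{eq:constr}, with $u=f(a)$. It follows that $G_f$ vanishes at $a$ to order at least $\mu(a,f(a))$. If the codeword $c$ of $f$ satisfies $\Pi(c)\le p^{p-k}\lambda^{-7p}$, then
\[
\sum_a\mu(a,f(a))\ge b\bigl(p\log\theta-\log\Pi(c)\bigr)-p\ge b\,(k\lambda+p\log\lambda-p)\ge b\,(k\lambda+2p).
\]
By \eqref{eq:deg}, this exceeds the degree of $G_f$. Hence $G_f=0$.

\subsection{Proof of Lemma~\ref{lem:roots}}

Starting from $G$, differentiate repeatedly with respect to the variable $Y_j$ of largest index which occurs. The total degree in these variables is less than $p$. We therefore obtain a sequence of at most $p$ nonzero small polynomials, the last of which involves only $X$.

If $G_f=0$, there are two consecutive members $H$ and $H'=\partial H/\partial Y_j$ with $H_f=0$ and $H'_f\ne0$. Here $Y_j$ is the variable of largest index in $H$. By \eqref{eq:deg}, $H'_f(\xi)\ne0$ for some $\xi\in\F_{p^2}$. Write $f(\xi+T)=\sum_tf_tT^t$, so that
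\[
f^{[i]}(\xi+T)=\sum_{t\ge0}\binom{t+i}{i}f_{t+i}T^t .
\]
For $t\ge1$, the coefficient of $T^t$ in $H_f(\xi+T)$ equals
\[
\binom{t+j}{j}H'(\xi,f_0,\dots,f_j)\,f_{t+j}+\bigl(\text{a polynomial in }f_0,\dots,f_{t+j-1}\bigr).
\]
The factor multiplying $f_{t+j}$ is nonzero whenever $t+j<p$. Since $\deg f<p$, the data $(H,\xi,f_0,\dots,f_j)$ determine $f$ recursively. There are $p^{O(d)}$ choices of these data. For each choice, we run the recursion and test the result in time $p^{O(d)}$. The total time is $e^{O(p)}$.

\section{Proofs of Lemmas~\ref{lem:var} and~\ref{lem:boost}}\label{app:cover}

\subsection{Proof of Lemma~\ref{lem:var}}

Let $\Xi=|\set C\cap\prod_iA_i|$, so that $\E[\Xi]=\nu$. Let $\chi$ be a nontrivial additive character of $\F$, and put
\[
\tau_i=\frac{p-\ell_i}{\ell_i(p-1)}\le\frac1{\ell_i}.
\]
Checking the cases $u=u'$ and $u\ne u'$ separately shows that
\[
\Pr[u,u'\in A_i]=\Bigl(\frac{\ell_i}p\Bigr)^2\Bigl(1+\tau_i\sum_{z\ne0}\chi\bigl(z(u-u')\bigr)\Bigr).
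\]
Multiply over $i$ and sum over all pairs of words of $\set C$. Orthogonality of characters gives
\[
\E[\Xi^2]=\nu^2\sum_{z\in\set C^\perp}\ \prod_{i\colon z_i\ne0}\tau_i,
\]
where $\set C^\perp$ is the dual of the underlying linear code. By the MDS property, a nonzero dual word has more than $k'$ nonzero entries, and at most $p^{|S|-k'}$ dual words have a given support $S$ with $|S|>k'$. Consequently,
\[
\frac{\mathrm{Var}(\Xi)}{\nu^2}\le p^{-k'}\sum_{S}\prod_{i\in S}\frac p{\ell_i}\le2^Np^{-k'}\prod_{i=1}^N\frac p{\ell_i}=\frac{2^N}\nu .
\]
Chebyshev's inequality completes the proof.

\subsection{Proof of Lemma~\ref{lem:boost}}

Let $S=\{a\colon\ell_a<J\}$. Since $(12J)^pp^{p-k}\le\prod_a\ell_a\le J^pp^{p-|S|}$, we have $|S|<k$.

Generate the sets as follows, independently for different $a$. For $a\in S$, start with one uniform element $u_a$. For $a\notin S$, start with the union of $J$ independent uniform subsets $A_{a,1},\dots,A_{a,J}$ of size $\lfloor\ell_a/J\rfloor$. In both cases, add uniformly chosen new elements until the size is $\ell_a$. The distribution of the resulting set $A_a$ is invariant under all permutations of $\F$, so it is uniform.

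Condition on $(u_a)_{a\in S}$. The codewords with $c_a=u_a$ on $S$, restricted to the other positions, form a coset of an MDS code of length $p-|S|$ and dimension $k-|S|$. For each $j$, Lemma~\ref{lem:var} applies to this coset and the box $\prod_{a\notin S}A_{a,j}$, with
\[
\nu=p^{k-p}\prod_{a\notin S}\lfloor\ell_a/J\rfloor\ge p^{k-p}\prod_{a\in\F}\frac{\ell_a}{2J}\ge6^p .
\]
Each of these $J$ independent boxes misses the coset with probability at most $3^{-p}$. If one of them meets it, then $\prod_aA_a$ meets $\RS_k$. The probability of a miss is thus at most $3^{-Jp}\le e^{-Jp}$.

\section{Proof of Lemma~\ref{lem:minima}}\label{app:minima}

For a given $c$, at most $g^2$ elements $c'$ satisfy $\Gamma(c')\cap\Gamma(c)\ne\emptyset$. A greedy choice therefore gives $g^2$ elements of the given set whose neighborhoods are pairwise disjoint. These neighborhoods contain at most $g^3$ elements in total, so their priorities are independent.

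The priorities in one neighborhood are distinct with probability at least $\frac12$. By symmetry, each chosen element is a $\Gamma$-minimum with probability at least $\frac1{2g}$. The probability that none is a $\Gamma$-minimum is at most $(1-\frac1{2g})^{g^2}\le e^{-g/2}$.

\end{document}
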